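\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\N}{\nabla}
\newcommand{\dX}{\partial X}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Div}{div}

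\begin{document}
\title[Sharp bound state estimates]{Sharp bound state estimates for planar relativistic operators and surface potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal constant in the Cwikel--Lieb--Rozenblum inequality for the square root of the Laplacian in the plane: a potential $V$ binds at most $\pi^{-1}\int V_+^2$ states. The same constant works for matrix potentials and for all magnetic fields, abelian or not. The proof rests on a conformally invariant index estimate for vector bundles over the three-dimensional hemisphere. This estimate also gives the sharp count of bound states for potentials carried by a plane or a sphere in $\R^3$, and the sharp lower bound for every conformal Steklov eigenvalue of the three-ball.
\end{abstract}
\maketitle

\section{Introduction}

According to the Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cwikel,Lieb,Rozenblum}, and its relativistic version due to Daubechies \cite{Dau}, the number of negative eigenvalues of $(-\Delta)^s-V$ on $\R^d$, $0<s<d/2$, is at most a constant times $\int V_+^{d/2s}$. To find the best constant is the endpoint case of the Lieb--Thirring problem \cite{LT,Frank}. Weyl's law gives one lower bound for it, and the sharp Sobolev inequality, which governs the appearance of the first bound state, gives another. Glaser, Grosse and Martin \cite{GGM} showed that in high dimensions neither is correct. The one-dimensional Lieb--Thirring problem, where there is no CLR endpoint for the Laplacian, was recently solved in \cite{RS,OpenAI}. Here we determine the CLR constant for $d=2$ and $s=\frac12$, that is, for a massless relativistic particle in the plane.

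Write $\cH_r$ for the Hermitian $r\times r$ matrices. Given a vector potential $A\in L^2_{\rm loc}(\R^2,\cH_r)^2$, let $T_A$ be the square root of the operator obtained by closing the form $\int|(\N+iA)f|^2$ on $C_c^\infty(\R^2,\C^r)$. Thus $T_0=\sqrt{-\Delta}$.

\begin{thm}\label{t:main}
For every such $A$ and every $V\in L^2(\R^2,\cH_r)$, the number of negative eigenvalues of $T_A-V$ is at most
\[
\frac1\pi\int_{\R^2}\tr V_+^2\,dx .
\]
Conversely, for all $N\geq1$ and $\epsilon>0$ there is a scalar potential $V$ with $\int V^2\leq\pi N+\epsilon$ such that $\sqrt{-\Delta}-V$ has at least $N$ negative eigenvalues.
\end{thm}

The constant $1/\pi$ is four times the semiclassical one. The best published upper bound for this ratio is the value $6.034$ given by the method of Lieb and Daubechies. For matrix potentials, the method of Hundertmark, Kunstmann, Ried and Vugalter \cite{HKRV}, optimized by Carvalho Corso and Ried \cite{CR}, gives $6.284$. The lower bound $4$ and the gap above it appear in the work of Frank and Laptev \cite{FL}. On the sphere our estimate reads as follows.

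\begin{cor}\label{c:sphere}
If $V\in L^2(\Sph^2)$ is real, then $\sqrt{-\Delta_{\Sph^2}+1/4}-V$ has at most $\pi^{-1}\int_{\Sph^2}V_+^2$ non-positive eigenvalues. Equality holds for $V=\frac12$.
\end{cor}

That a single bound state is extremal is not a formal fact. In dimension $d$, the constant potential $\frac{d+1}2$ on $\Sph^d$ beats the one-state value by the factor $(d+2)\big(\frac{d-1}{d+1}\big)^d$, and this exceeds one for $d\geq6$. Our argument is special to the plane, and it leaves the constant for $\sqrt{-\Delta}$ in higher dimensions undetermined.

The second result concerns Schr\"odinger operators in $\R^3$ whose potential is concentrated on a surface.

\begin{thm}\label{t:surface}
Let $\Sigma\subset\R^3$ be a plane or a round sphere, let $A\in L^2_{\rm loc}(\R^3,\cH_r)^3$, and let $V\in L^2(\Sigma,\cH_r)$. Then the index of the form
\[
\int_{\R^3}|(\N+iA)u|^2-\int_\Sigma\ip{u,Vu},\qquad u\in C^\infty_c(\R^3,\C^r),
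\]
is at most $\frac1{4\pi}\int_\Sigma\tr V_+^2$. The constant is optimal.
\end{thm}

The last result is geometric. Let $g$ be a metric on the closed ball $B^3$ conformal to the Euclidean one, with scalar curvature $R_g$ and boundary mean curvature $H_g$ (the sum of the principal curvatures). Let $\sigma_1(g)<\sigma_2(g)\leq\cdots$ be the eigenvalues of the conformal Steklov problem
\[
-\Delta_gu+\tfrac18R_gu=0\ \text{ in }B^3,\qquad \N_\nu u+\tfrac14H_gu=\sigma u\ \text{ on }\partial B^3 .
\]

\begin{thm}\label{t:steklov}
For every $k\geq1$,
\[
\inf_g\ \sigma_k(g)^2\Area(\partial B^3,g)=\pi k .
\]
\end{thm}

For $k=1$ this is the trace inequality of Escobar \cite{Escobar88} and Beckner \cite{Beckner}. For $k=2$ it follows by considering nodal domains, as for the second Yamabe invariant of Ammann and Humbert \cite{AH}. That argument stops at $k=2$.

All of these statements come from one index estimate on vector bundles, proved in Section \ref{s:general}. An estimate of the same kind, in dimension four, is due to Gursky, Kelleher and Streets \cite{GKS}. They count the non-positive eigenvalues of a conformally covariant operator on a bundle by passing to a quantity which does not see the connection, and then apply the Sobolev inequality of the conformal class. Their quantity is the norm of the heat kernel, estimated as in Li--Yau \cite{LY}, and their bound carries a factor $e^2$. To lose nothing, we use instead the matrix of pointwise inner products of all the bound states. Kato's inequality survives, with the Dirichlet energy of the norm replaced by the Fisher information of Helstrom \cite{Helstrom}; the connection which gives equality is Uhlmann's \cite{Uhlmann}. We then optimize over all bundles and connections. Optimization with a fixed number of bound states, and the bubbling that comes with it, was studied for scalar potentials by Frank, Gontier and Lewin \cite{FGL}; see \cite{LZ} for fractional operators.

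Each bubble gives a matrix potential at the threshold of positivity, and the main point is to show that this potential is diagonal. We solve a matrix Riccati inequality, a device familiar in one dimension from Benguria and Loss \cite{BL}, and prove a noncommutative form of the integral identity of Obata \cite{Obata} and Escobar \cite{Escobar90}. In three dimensions that identity carries no weight, so it can be written for matrices, and the commutators turn out to have the good sign.

\section{General index estimate}\label{s:general}

Let $X$ be the closed upper hemisphere of the unit sphere $\Sph^3$, with outer normal $\nu$. For a Hermitian vector bundle $\cE\to X$ with a smooth metric connection $\N$, put
\[
Q(u)=\int_X\big(|\N u|^2+\tfrac34|u|^2\big).
\]
This is the form of the conformal Laplacian, since $\dX$ is totally geodesic. The aim of the section is the following.

\begin{thm}\label{t:general}
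Let $V\in L^2(\dX,\End\cE)$ be self-adjoint. If $Q(u)\leq\int_{\dX}\ip{u,Vu}$ for all $u$ in an $N$-dimensional subspace of $H^1(X,\cE)$, then
\[
N\leq\frac1\pi\int_{\dX}\tr V_+^2 .
\]
\end{thm}

We prove it in \S\ref{ss:proof}, after several lemmas.

\subsection{Background}

Stereographic projection identifies $X$, minus a boundary point, with the closure of the open half-space $\HH=\R^2\times(0,\infty)$. The round metric becomes $\varphi^4dx^2$ with $\varphi^2=2/(1+|x|^2)$. Multiplication by $\varphi$ preserves the boundary $L^4$ norm, and
\[
Q(u)=\int_\HH|\N(\varphi u)|^2 .
\]
For functions it identifies $H^1(X)$ with $\dot H^1(\HH)=\{f\in L^6:\N f\in L^2\}$. We move between the two pictures without changing notation. The sharp trace inequality \cite{Escobar88,Beckner} states that
\begin{equation}\label{e:trace}
\sqrt\pi\,\|f\|_{L^4(\dX)}^2\leq Q(f)\qquad\text{for all } f\in H^1(X).
\end{equation}

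Inner products are linear in the second variable. Matrices carry the Hilbert--Schmidt norm, $\cP_k\subset\cH_k$ is the positive semidefinite cone, and $\{\cdot,\cdot\}$ is the anticommutator. The indices $i,j,l$ of a tensor refer to an orthonormal frame and are summed when repeated.

By a \emph{$k$-tuple} we mean a bundle with metric connection over $X$, together with smooth sections $v=(v_1,\dots,v_k)$. We view $v(x)$ as a linear map $\C^k\to\cE_x$, and set
\[
\rho_v=v^*v:X\to\cP_k,\qquad E_v=\big(Q(v_a,v_b)\big)_{a,b}\in\cP_k .
\]
Both quantities add when we take the direct sum of two $k$-tuples.

\subsection{Linear algebraic estimates}

For a $\cP_k$-valued function $\rho$ of class $W^{1,1}$, define pointwise
\begin{equation}\label{e:fisher}
\fI(\rho)=\sup_Y\big\{-\tr(Y_i\N_i\rho)-\tr(\rho Y_iY_i)\big\}\in[0,\infty],
\end{equation}
where $Y$ runs over covectors with values in $\cH_k$. For $k=1$ we have $\fI(u^2)=|\N u|^2$.

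\begin{lemma}\label{l:fisher}
The quantity $\fI$ has the following properties.
\begin{enumerate}
\item[(a)] Where $\fI(\rho)$ is finite, the supremum is attained exactly at the solutions $Y$ of
\begin{equation}\label{e:sld}
\N_i\rho=-\{Y_i,\rho\}.
\end{equation}
If $\rho$ is positive definite, there is exactly one solution.
\item[(b)] On a bounded open set $U$, the functional $\int_U\fI(\rho)$ is convex and weakly lower semicontinuous in $W^{1,1}(U)$.
\item[(c)] We have $|\N\sqrt{\tr\rho}|^2\leq\fI(\rho)$ and $|\N\rho|^2\leq4\,\fI(\rho)\tr\rho$. If $\rho$ is smooth and positive definite, then $|\N\sqrt\rho|^2\leq2\,\fI(\rho)$.
\item[(d)] For a positive function $\psi$,
\[
\fI(\psi\rho)=\psi\,\fI(\rho)+\tfrac12\N\psi\cdot\N\tr\rho+\frac{|\N\psi|^2}{4\psi}\tr\rho .
\]
\item[(e)] Every $k$-tuple satisfies $\fI(\rho_v)\leq|\N v|^2$. Every smooth positive definite $\rho$ equals $\rho_v$ for some $k$-tuple for which equality holds.
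\end{enumerate}
\end{lemma}

\begin{proof}
Work in an eigenbasis of $\rho$, with eigenvalues $\rho_a$. Completing the square in each entry of $Y$ gives (a), together with
\[
\fI(\rho)=\frac12\sum_{i,a,b}\frac{|(\N_i\rho)_{ab}|^2}{\rho_a+\rho_b}\qquad(0/0=0).
\]
This formula gives (d) and the second inequality in (c). It also gives the third, since $(\N\sqrt\rho)_{ab}=(\N\rho)_{ab}/(\sqrt{\rho_a}+\sqrt{\rho_b})$. For the first, take $Y$ scalar in \eqref{e:fisher}. Next, $\int_U\fI(\rho)$ is the supremum, over bounded measurable $Y$, of the integrals of the expressions in \eqref{e:fisher}. These are continuous linear functionals of $\rho$, so (b) follows.

The inequality in (e) follows from
\begin{equation*}
0\leq|\N v+vY|^2=|\N v|^2+\tr(Y_i\N_i\rho_v)+\tr(\rho_vY_iY_i).
\end{equation*}
For the last claim, let $Y$ solve \eqref{e:sld}. On the trivial bundle take $v=\sqrt\rho$ and the connection $d+\omega$, where $\omega=-(dv+vY)v^{-1}$. It is metric, because $v(\omega+\omega^*)v=-d\rho-\{Y,\rho\}=0$, and it satisfies $\N v=-vY$.
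\end{proof}

Define
\[
\cF(\rho)=\int_X\big(\fI(\rho)+\tfrac34\tr\rho\big),\qquad
\cD_k=\{\rho\in W^{1,3/2}(X,\cP_k):\cF(\rho)<\infty\}.
\]
By (c) and \eqref{e:trace},
\begin{equation}\label{e:trace2}
\sqrt\pi\,\|\rho\|_{L^2(\dX)}\leq\cF(\rho).
\end{equation}
By (d), the difference $\fI(\rho)-|\N\sqrt{\tr\rho}|^2$ is multiplied by $\psi$ when $\rho$ is. So the conformal invariance of $Q$ gives $\cF(\rho)=\int_\HH\fI(\varphi^2\rho)$, the right side being computed in the flat metric.

We call $W\in L^2(\dX,\cP_k)$ \emph{subcritical} if
\begin{equation}\label{e:sub}
\int_{\dX}\tr(W\rho)\leq\cF(\rho)
\end{equation}
for all smooth positive definite $\rho$.

\begin{lemma}\label{l:density}
If $W$ is subcritical, then \eqref{e:sub} holds for all $\rho\in\cD_k$.
\end{lemma}

\begin{proof}
Extend $\rho$ evenly to $\Sph^3$. Average its rotations against a smooth approximate identity on $\mathrm{SO}(4)$ which is invariant under conjugation by $\mathrm O(4)$. The averages are smooth and even, and by convexity their value of $\cF$ is at most $\cF(\rho)$. They converge to $\rho$ in $W^{1,3/2}$, hence in $L^2(\dX)$. Adding small multiples of the identity makes them positive definite.
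\end{proof}

To an $\cH_k$-valued one-form $Y$ we attach the following tensors:
\begin{align*}
S_{ij}&=\tfrac12(\N_iY_j+\N_jY_i),&\Omega_{ij}&=\tfrac12(\N_iY_j-\N_jY_i),&D&=\N_iY_i,\\
P_{ij}&=\tfrac12\{Y_i,Y_j\},&K_{ij}&=\tfrac12[Y_i,Y_j],&M&=Y_iY_i .
\end{align*}
We also need the trace-free part of $S+2P$,
\[
Z_{ij}=S_{ij}+2P_{ij}-\tfrac13(D+2M)g_{ij}.
\]

\begin{lemma}\label{l:algebra}
Let $Y\in H^1$. Then
\begin{equation}\label{e:alg}
|P|^2+|K|^2=\tr M^2,\qquad \N_i\tr(Y_iM)=\tr(DM)+2\ip{S,P}.
\end{equation}
If $\rho\in H^2$ satisfies \eqref{e:sld}, then
\begin{equation}\label{e:second}
\Delta\rho=2Y_i\rho Y_i-\{D-M,\rho\},\qquad\{\Omega_{ij},\rho\}=[\rho,K_{ij}].
\end{equation}
In particular, $|\Omega|\leq|K|$ wherever $\rho$ is positive definite.
\end{lemma}

\begin{proof}
The identities \eqref{e:alg} follow by expanding and using the cyclicity of the trace. Differentiating \eqref{e:sld} gives
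\[
\N_i\N_j\rho=-\{\N_iY_j,\rho\}+Y_jY_i\rho+Y_j\rho Y_i+Y_i\rho Y_j+\rho Y_iY_j .
\]
The contraction and the antisymmetric part of this equation are \eqref{e:second}. In an eigenbasis of $\rho$, the second identity reads $(\rho_a+\rho_b)(\Omega_{ij})_{ab}=(\rho_a-\rho_b)(K_{ij})_{ab}$.
\end{proof}

\subsection{A Riccati inequality}

We now attach a one-form $Y$ to a subcritical potential. We begin with smooth potentials for which \eqref{e:sub} is strict.

\begin{lemma}\label{l:barrier}
Let $W:\dX\to\cP_k$ be smooth. Suppose that, for some $\theta<1$, we have $\int_{\dX}\tr(W\rho)\leq\theta\cF(\rho)$ for all $\rho\in\cD_k$. Then there is a smooth positive definite $\rho$ such that the solution $Y$ of \eqref{e:sld} satisfies
\begin{equation}\label{e:barrier}
D-M+\tfrac34=\rho^{-1}\ \text{ in }X,\qquad Y_\nu=-W\ \text{ on }\dX .
\end{equation}
\end{lemma}

\begin{proof}
We use the continuity method, replacing $W$ by $tW$ with $0\leq t\leq1$. By \eqref{e:second}, the system is equivalent to
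\begin{equation}\label{e:system}
\Delta\rho=2Y_i\rho Y_i+\tfrac32\rho-2I,\qquad\N_\nu\rho=t\{W,\rho\}.
\end{equation}
For $t=0$ it is solved by $\rho=\frac43I$.

The pair $(D-M+\frac34-\rho^{-1},-Y_\nu)$ consists of the interior and boundary parts of the first variation of $\cF(\rho)-\int_X\log\det\rho$. Since $\cF$ is convex, the second variation in a direction $\eta$ is at least $\int_X\tr(\rho^{-1}\eta)^2$. So the linearization of this pair is injective. After composition with $\{\cdot,\rho\}$ it is $(-\Delta,\N_\nu)$ plus terms of lower order. It is therefore an isomorphism $C^{2,\alpha}(X)\to C^\alpha(X)\times C^{1,\alpha}(\dX)$, and the set of $t$ for which there is a solution is open. To show that it is closed, we bound solutions independently of $t$.

\emph{Upper bound.} Integrating the trace of \eqref{e:system} gives $\cF(\rho)-t\int_{\dX}\tr(W\rho)=k\Vol(X)$. Hence $\cF(\rho)$ is bounded, and so is the $L^3$ norm of $f=\tr\rho$. Also $\Delta f\geq-2k$ and $\N_\nu f\leq Cf$. The local maximum principle then bounds $\sup f$.

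\emph{Lower bound.} The function $\ell=\log\det\rho$ has $\N\ell=-2\tr Y$. Thus
\[
\Delta\ell=-2\tr M-2\tr\rho^{-1}+\tfrac32k,\qquad\N_\nu\ell=2t\tr W\geq0 .
\]
At a minimum point of $\ell$ we have $\Delta\ell\geq0$; if the point is on the boundary this follows from Hopf's lemma. So $\tr\rho^{-1}\leq\frac34k$ at that point, and $\det\rho\geq(4/3)^k$ everywhere. Together with the upper bound, this gives $cI\leq\rho\leq CI$.

\emph{Gradient bound.} Suppose that $\sup|\N\rho|\to\infty$ along a sequence of solutions. Rescale about the maximum points so that the maximum becomes one. By the $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$ to a nonconstant solution of $\Delta\rho=2Y_i\rho Y_i$ with $cI\leq\rho\leq CI$. The limit is defined on $\R^3$, or on a half-space with $\N_\nu\rho=0$, in which case we reflect it. It satisfies $\Delta\rho\geq0$ as a matrix, and $\Delta\log\det\rho=-2\tr M\leq0$.

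The means of $\rho$ over the balls $B_R(x)$ therefore increase with $R$ to a matrix $\rho_\infty\geq\rho(x)$. This matrix is independent of $x$, because $\rho$ is bounded. The means of $\rho_\infty-\rho\geq0$ tend to zero, so the means of $\log\det\rho$ tend to $\log\det\rho_\infty$. Superharmonicity now gives $\det\rho(x)\geq\det\rho_\infty$. Hence $\rho\equiv\rho_\infty$, a contradiction.

Once the gradient is bounded, linear theory applied to \eqref{e:system} bounds all higher derivatives.
\end{proof}

The next proposition is the noncommutative Obata identity. A superscript $\top$ denotes the part tangent to $\dX$.

\begin{prop}\label{p:riccati}
Let $W\in L^\infty\cap H^{1/2}(\dX,\cP_k)$ be subcritical. Then there is an $\cH_k$-valued one-form $Y\in H^1(X)$ such that
\begin{equation}\label{e:riccati}
\mu:=D-M+\tfrac34\geq0\ \text{ in }X,\qquad Y_\nu=-W\ \text{ on }\dX,
\end{equation}
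and
\begin{equation}\label{e:obata}
\int_X\big(|Z|^2+|\Omega|^2+2|K|^2\big)\leq\cB(Y,W):=-2\int_{\dX}\tr\big(Y^\top\!\cdot\N^\top W+WM-\tfrac14W\big).
\end{equation}
The first term of $\cB$ is understood as the pairing of $H^{1/2}$ with $H^{-1/2}$.
\end{prop}

\begin{proof}
\emph{Step 1: the identity.} Suppose first that $W$ is as in Lemma \ref{l:barrier}, and take $Y$ from that lemma, so that $\mu=\rho^{-1}$. We have $|S|^2=\tr(\N_iY_j\N_jY_i)+|\Omega|^2$. Integrate by parts twice, using that the Ricci tensor is $2g$ and that $\dX$ is totally geodesic. This gives
\begin{equation}\label{e:reilly}
\int_X|S|^2=\int_X\big(\tr D^2-2\tr M+|\Omega|^2\big)-2\int_{\dX}\tr(Y^\top\!\cdot\N^\top W).
\end{equation}
By \eqref{e:alg},
\begin{equation}\label{e:SP}
\int_X\ip{S,P}=-\tfrac12\int_X\tr(DM)-\tfrac12\int_{\dX}\tr(WM).
\end{equation}
Insert these formulas and \eqref{e:alg} into $|Z|^2=|S|^2+4\ip{S,P}+4|P|^2-\frac13\tr(D+2M)^2$. The terms quadratic in $D$ and $M$ factor, and we get
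\begin{equation}\label{e:factor}
\begin{split}
\int_X\big(|Z|^2+4|K|^2-|\Omega|^2\big)={}&\tfrac23\int_X\tr\big((D-M)(D-4M)\big)-2\int_X\tr M\\
&-2\int_{\dX}\tr\big(Y^\top\!\cdot\N^\top W+WM\big).
\end{split}
\end{equation}
Since $\N\mu=\{Y,\mu\}$, the divergence theorem gives
\begin{equation}\label{e:muD}
\int_X\tr D=-\int_{\dX}\tr W,\qquad
\int_X\tr(\mu D)=-2\int_X\tr(\mu M)-\int_{\dX}\tr(\mu W)\leq-2\int_X\tr(\mu M).
\end{equation}
Substitute $D-M=\mu-\frac34$ in \eqref{e:factor}. The terms in $\int_X\tr M$ cancel. Using \eqref{e:muD} and $|\Omega|\leq|K|$, we obtain
\begin{equation}\label{e:obata2}
\int_X\big(|Z|^2+|\Omega|^2+2|K|^2+4\tr(\mu M)\big)\leq\cB(Y,W).
\end{equation}

\emph{Step 2: an $H^1$ bound.} In this step, constants depend only on $k$ and on the norms of $W$ in $L^\infty$ and $H^{1/2}$. From \eqref{e:muD},
\[
\int_X\tr M=\int_X\tr(D-\mu+\tfrac34)\leq C,\qquad
\int_X\tr\mu^2=\int_X\tr\big(\mu(D-M+\tfrac34)\big)\leq\tfrac34\int_X\tr\mu .
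\]
So $Y$ and $\mu$ are bounded in $L^2$. Put $L=1+\|Y\|_{H^1}$. By the trace theorem, $\cB(Y,W)\leq CL$ and
\[
\int_{\dX}\tr(WM)\leq C\|Y\|_{L^2}\|Y\|_{H^1}\leq CL .
\]
Next, \eqref{e:alg} and \eqref{e:SP} give
\[
\int_X\ip{Z,P}=\int_X\big(\tfrac12\tr M^2-\tfrac56\tr(\mu M)+\tfrac58\tr M-2|K|^2\big)-\tfrac12\int_{\dX}\tr(WM).
\]
Since $\ip{Z,P}\leq|Z|^2+\frac14\tr M^2$, it follows from \eqref{e:obata2} that $\int_X\tr M^2\leq CL$. Finally,
\[
\N Y=Z+\Omega-2P+\big(M+\tfrac13\mu-\tfrac14\big)g .
\]
Thus $L^2\leq CL$, and $Y$ is bounded in $H^1$.

\emph{Step 3: general $W$.} Smooth $W$ by the heat semigroup of $\dX$. This gives uniformly bounded $\cP_k$-valued functions converging to $W$ in $H^{1/2}$. By \eqref{e:trace2} and Lemma \ref{l:density}, we may multiply them by constants tending to one and obtain potentials $W_n$ to which Lemma \ref{l:barrier} applies. By Step 2, a subsequence of the forms $Y_n$ converges weakly in $H^1$ to some $Y$. It converges strongly in $L^4(X)$ and $L^3(\dX)$, and weakly in $H^{1/2}(\dX)$. So \eqref{e:riccati} passes to the limit and $\cB(Y_n,W_n)\to\cB(Y,W)$. Lower semicontinuity in \eqref{e:obata2} gives \eqref{e:obata}.
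\end{proof}

\subsection{Rigidity at the threshold}

\begin{prop}\label{p:rigid}
Let $\sigma\in\cD_k$. Suppose that $W=\sigma|_{\dX}$ is subcritical and that $\cF(\sigma)=\int_{\dX}\tr W^2$. Then $\sigma$ is diagonal in a fixed orthonormal basis of $\C^k$. Each diagonal entry is either zero or $u^2$, where $u$ is a smooth positive solution of
\begin{equation}\label{e:bubble}
-\Delta u+\tfrac34u=0\ \text{ in }X,\qquad\N_\nu u=u^3\ \text{ on }\dX .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: $\sigma$ is bounded.} By Lemma \ref{l:density}, $\sigma$ minimizes $\cF(\rho)-\int_{\dX}\tr(W\rho)$ over $\cD_k$. Let $w=\sqrt{\tr\sigma}\in H^1$, and let $\psi=\min(w,T)^{2\beta}$ with $\beta\geq1$. Differentiating along $(1+t\psi)\sigma$ by means of Lemma \ref{l:fisher}(d), we find
\[
\int_X\big(\psi\,\fI(\sigma)+w\N\psi\cdot\N w+\tfrac34\psi w^2\big)=\int_{\dX}\psi\tr W^2\leq\int_{\dX}\psi w^4 .
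\]
Since $\fI(\sigma)\geq|\N w|^2$, the function $h=w\min(w,T)^\beta$ satisfies
\[
Q(h)\leq(1+\beta)\int_{\dX}w^2h^2 .
\]
This is the starting point of the Brezis--Kato iteration \cite{BK}. The function $w^2\in L^2(\dX)$ is the sum of a bounded function and one of small $L^2$ norm, and the latter is absorbed by \eqref{e:trace}. Letting $T\to\infty$, we see that $w\in L^{2+2\beta}(\dX)$ implies $w\in L^{4+4\beta}(\dX)$. So $w\in L^p(\dX)$ for all $p<\infty$, and Moser iteration of the same inequality gives $w\in L^\infty(X)$. By Lemma \ref{l:fisher}(c) we have $\sigma\in L^\infty\cap H^1$, and hence $W\in L^\infty\cap H^{1/2}$.

\emph{Step 2: the first order equation.} Let $Y$ and $\mu$ be given by Proposition \ref{p:riccati}. Then
\[
0\leq\int_X\tr(\sigma\mu)=\int_X\big(-\tr(Y_i\N_i\sigma)-\tr(\sigma M)+\tfrac34\tr\sigma\big)-\int_{\dX}\tr W^2\leq\cF(\sigma)-\int_{\dX}\tr W^2=0 .
\]
Equality holds throughout. By Lemma \ref{l:fisher}(a),
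\begin{equation}\label{e:slack}
\N\sigma=-\{Y,\sigma\},\qquad\mu\sigma=0 .
\end{equation}
In particular $\sigma\in W^{1,6}\cap H^2$, and \eqref{e:second} holds for $\sigma$.

\emph{Step 3: a Pohozaev identity.} Put $\Theta_{ij}=\tr(\sigma P_{ij})$, $e=\tr(\sigma M)$ and $f=\tr\sigma$. All of these lie in $W^{1,3/2}$. By \eqref{e:slack},
\[
\N_i\Theta_{ij}-\tfrac12\N_je=\tr\Big(\sigma\big(-\{Y_i,P_{ij}\}+\tfrac12\{D+M,Y_j\}+\{Y_i,\Omega_{ij}\}\big)\Big).
\]
By \eqref{e:second}, we may replace $\{Y_i,\Omega_{ij}\}$ by $[K_{ij},Y_i]$ under the trace. Moreover $[K_{ij},Y_i]-\{Y_i,P_{ij}\}=-\{M,Y_j\}$. So the right side is $\frac12\tr(\sigma\{\mu-\frac34,Y_j\})=\frac38\N_jf$. Together with the trace of the first identity in \eqref{e:second}, this shows that
\[
\N_i\Theta_{ij}=\tfrac12\N_j\big(e+\tfrac34f\big),\qquad\Delta f=2e+\tfrac32f .
\]
Let $z$ be the height function of the hemisphere. It satisfies $\N^2z=-zg$, and on $\dX$ we have $z=0$ and $\N z=-\nu$. Integrating $\N_i(\Theta_{ij}\N_jz)$ gives
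\[
-\int_{\dX}\Theta_{\nu\nu}=-\tfrac12\int_{\dX}\big(e+\tfrac34f\big)+\tfrac12\int_Xz\big(e+\tfrac94f\big).
\]
The last term equals $\frac14\int_Xz(\Delta f+3f)=\frac14\int_{\dX}f$. Therefore
\begin{equation}\label{e:poho}
\int_{\dX}\big(e-2\Theta_{\nu\nu}+\tfrac14f\big)=0 .
\end{equation}
On the other hand, $W=\sigma$ on $\dX$, so \eqref{e:slack} gives $\tr(Y^\top\!\cdot\N^\top W)=-2(e-\Theta_{\nu\nu})$. Hence $\cB(Y,W)$ is twice the integral in \eqref{e:poho}. By \eqref{e:obata}, we conclude that $Z=\Omega=K=0$.

\emph{Step 4: diagonalization.} Put $\tau=\frac13(D+2M)\in L^2$. The $Y_i$ commute, and
\begin{equation}\label{e:ode}
\N_iY_j=\tau g_{ij}-2Y_iY_j,\qquad\N_i\tau=-Y_i(2\tau+1).
\end{equation}
The first equation is $Z=\Omega=K=0$. The second follows from it and the Ricci identity $\N_j\N_iY_j-\N_i\N_jY_j=2Y_i$, whose left side is $-2\N_i\tau-4Y_i\tau$. Starting from $Y\in L^6$ and $\tau\in L^2$, the system \eqref{e:ode} gives successively $\tau\in L^3$, then $Y\in L^p$ and $\tau\in L^p$ for all $p<\infty$, and then smoothness up to the boundary.

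Since $\N_i\tau$ is Hermitian, $\tau$ commutes with each $Y_i$. Choose an orthonormal basis of $\C^k$ in which $\tau$ and the $Y_i$ are diagonal at one point. Along any curve, \eqref{e:ode} is an ordinary differential equation which preserves diagonal matrices. So $Y$ is diagonal everywhere. Its entries are closed one-forms, and we write $Y_{aa}=-\N\log u_a$ with $u_a$ smooth and positive.

By \eqref{e:slack}, $\sigma_{ab}=c_{ab}u_au_b$ with constants $c_{ab}$. On the boundary $\sigma=-Y_\nu$ is diagonal, so $c_{ab}=0$ for $a\neq b$. If $c_{aa}>0$, normalize $u_a$ so that $c_{aa}=1$. Then $\mu_{aa}=0$ by \eqref{e:slack}. This equation and $Y_\nu=-\sigma$ are exactly \eqref{e:bubble}.
\end{proof}

We shall use two properties of a positive solution $u$ of \eqref{e:bubble}. First, by \eqref{e:trace},
\begin{equation}\label{e:mass}
Q(u)=\int_{\dX}u^4\geq\pi .
\end{equation}
Second, integration by parts shows that every $\phi\in H^1(X)$ satisfies
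\begin{equation}\label{e:ground}
Q(\phi)-\int_{\dX}u^2|\phi|^2=\int_Xu^2|\N(\phi/u)|^2 .
\end{equation}

\subsection{The proof of Theorem \ref{t:general}}\label{ss:proof}

For an $N$-tuple $v$ with $E_v$ positive definite, set
\[
q_v(G)=\int_{\dX}\tr(G\rho_vG\rho_v),\qquad
\cJ(v)=\sup_{G\in\cP_N}\big\{\tr(GE_v)-\tfrac12q_v(G)\big\}.
\]
The number $\cJ(v)$ does not change when $v$ is replaced by another basis of its span. Note that for $\rho,\rho'\in\cP_N$, the expression $\tr(G\rho G\rho')=|\rho^{1/2}G\rho'^{1/2}|^2$ is a nonnegative, hence convex, quadratic form in $G\in\cH_N$.

\begin{prop}\label{p:minmax}
Every such $N$-tuple satisfies $\cJ(v)\geq\pi N/2$.
\end{prop}

\begin{proof}
Let $b$ be the infimum of $\cJ$ over all these $N$-tuples, on all bundles with connection, and suppose that $b<\pi N/2$.

\emph{Step 1: bubbles.} Take a minimizing sequence $v_n$ with $E_{v_n}=I$, and write $\rho_n$ and $q_n$ for $\rho_{v_n}$ and $q_{v_n}$. We may assume that $\rho_n$ is positive definite everywhere. Indeed, form the direct sum with $\sqrt\epsilon$ times the standard frame of the trivial flat bundle. This does not decrease $q_n$ on $\cP_N$, and it multiplies the energy matrix by $1+C\epsilon$. So it multiplies $\cJ$ by at most $(1+C\epsilon)^2$, and we can normalize again. Optimizing over multiples of $G$ shows that, for large $n$,
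\begin{equation}\label{e:coercive}
q_n(G)\geq\frac{(\tr G)^2}{\pi N}\qquad\text{for all }G\in\cP_N .
\end{equation}

We now work on $\HH$. By Lemma \ref{l:fisher}(c) and (e), the functions $R_n=\sqrt{\rho_n}$ are bounded in $\dot H^1(\HH)$. So their traces are bounded in $\dot H^{1/2}(\R^2)$. G\'erard's profile decomposition \cite{Gerard} provides a subsequence, profiles $R^j\in\dot H^{1/2}(\R^2)$, points $x_n^j\in\R^2$ and scales $\lambda_n^j>0$ with the following properties. For $j\neq l$,
\begin{equation}\label{e:orth}
\big|\log(\lambda_n^j/\lambda_n^l)\big|+|x_n^j-x_n^l|/\lambda_n^j\to\infty,
\end{equation}
and
\[
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|R_n-\sum_{j\leq J}(\lambda_n^j)^{-1/2}R^j\Big(\frac{\cdot-x_n^j}{\lambda_n^j}\Big)\Big\|_{L^4(\R^2)}=0 .
\]
(Apply the theorem to each matrix entry, and merge the sequences of points and scales which are not separated in the sense of \eqref{e:orth}.)

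The maps $x\mapsto x_n^j+\lambda_n^jx$ are conformal diffeomorphisms of $X$. Let $v_n^j$ be the pullback of $v_n$ under this map, multiplied by $(\lambda_n^j)^{1/2}$. It has the same energy matrix as $v_n$. Put $\rho_n^j=\rho_{v_n^j}$. Along a further subsequence, $(\rho_n^j)^{1/2}$ converges weakly in $\dot H^1(\HH)$ for each $j$, and the limit has trace $R^j$. Call the square of the limit $\rho^j$. Then $\rho_n^j\to\rho^j$ weakly in $W^{1,1}(U)$ for each open $U\Subset\HH$, and weakly in $L^2(\R^2)$. By \eqref{e:orth}, products of different profiles have integrals tending to zero. Hence
\begin{equation}\label{e:q}
q_n(G)\to q(G):=\sum_j\int_{\R^2}\tr(G\rho^jG\rho^j).
\end{equation}
Also by \eqref{e:orth}, for $U\Subset\HH$ any finitely many of the sets $x_n^j+\lambda_n^jU$ are disjoint when $n$ is large. Apply Lemma \ref{l:fisher}(b) and (e) to the tuples $v_nB^*$ on these sets. We obtain, for every matrix $B$ with $N$ columns,
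\begin{equation}\label{e:lsc}
\sum_j\cF(B\rho^jB^*)\leq\tr(B^*B).
\end{equation}

By \eqref{e:coercive} and \eqref{e:q}, we have $b=\max_{\cP_N}(\tr G-\frac12q(G))$, and $b>0$. The set $\cG$ of maximizers is compact and convex. Varying $G\in\cG$ by scaling, and by adding positive multiples of $aa^*$, gives
\begin{equation}\label{e:kkt}
\tr G=q(G)=2b,\qquad|a|^2\leq\sum_j\int_{\R^2}\ip{\rho^ja,G\rho^ja}\quad\text{for all }a\in\C^N .
\end{equation}

\emph{Step 2: each bubble is at the threshold.} For an index $j$ and any $N$-tuple $v'$, consider the concave function
\[
\Phi_{j,v'}(G)=\tr(GE_{v'})-\int_{\R^2}\tr(G\rho^jG\rho_{v'}).
\]
We claim that there is a $G\in\cG$ at which all of these functions are nonnegative.

Let $\Phi=\sum c_\alpha\Phi_{j_\alpha,v'_\alpha}$ be a finite convex combination, and let $t>0$. Move $v'_\alpha$ to the point $x_n^{j_\alpha}$ and the scale $\lambda_n^{j_\alpha}$, and multiply it by $\sqrt{tc_\alpha}$. Form the direct sum of these tuples with $v_n$. The value of $\cJ$ on the direct sum is at least $b$. Discard the non-positive term of order $t^2$ and let $n\to\infty$, noting that the maximizers stay bounded by \eqref{e:coercive}. This gives
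\[
b\leq\max_{G\in\cP_N}\big\{\tr G-\tfrac12q(G)+t\Phi(G)\big\}.
\]
A maximizer $G_t$ therefore has $\Phi(G_t)\geq0$. As $t\to0$, the $G_t$ accumulate at a point of $\cG$. So $\max_{\cG}\Phi\geq0$ for every convex combination $\Phi$. By the minimax theorem, any finitely many of the $\Phi_{j,v'}$ are nonnegative at a common point of $\cG$. The claim follows by compactness.

Fix this $G$. Write $G=B^*B$, where $B$ is a $k\times N$ matrix of rank $k$, and put $\sigma^j=B\rho^jB^*$. By \eqref{e:lsc}, $\sigma^j\in\cD_k$. Let $\rho$ be a smooth positive definite $k\times k$ matrix function on $X$. Lemma \ref{l:fisher}(e) gives a $k$-tuple $v''$ with $\rho_{v''}=\rho$ and $\tr E_{v''}=\cF(\rho)$. For $v'=v''(BB^*)^{-1}B$ we have $v'B^*=v''$, so $\Phi_{j,v'}(G)\geq0$ says that
\[
\int_{\dX}\tr(\sigma^j\rho)\leq\cF(\rho).
\]
Thus $\sigma^j|_{\dX}$ is subcritical. By Lemma \ref{l:density}, \eqref{e:lsc} and \eqref{e:kkt},
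\[
q(G)=\sum_j\int_{\dX}\tr(\sigma^j)^2\leq\sum_j\cF(\sigma^j)\leq\tr G=q(G).
\]
So equality holds for each $j$, and Proposition \ref{p:rigid} applies to every $\sigma^j$.

List the nonzero diagonal entries of all the $\sigma^j$ as $u_\alpha^2$. Let $j(\alpha)$ be the index of the bubble to which $u_\alpha$ belongs, let $e_\alpha\in\C^k$ be the corresponding basis vector, and put $\beta_\alpha=B^*e_\alpha$. By \eqref{e:mass},
\begin{equation}\label{e:total}
\sum_\alpha\int_\HH|\N u_\alpha|^2=\sum_\alpha\int_{\R^2}u_\alpha^4=\tr G=2b<\pi N,
\end{equation}
and each term is at least $\pi$. Hence there are fewer than $N$ indices $\alpha$.

\emph{Step 3: the bubbles cannot bind $N$ states.} For $a\in\C^N$ put
\[
\phi_\alpha=u_\alpha^{-1}\ip{\beta_\alpha,\rho^{j(\alpha)}a}.
\]
This is linear in $a$, and $|\phi_\alpha|^2\leq\ip{a,\rho^{j(\alpha)}a}$. So $\phi_\alpha$ lies in $L^6(\HH)$ and its trace lies in $L^4(\R^2)$. By the count above, we can choose a unit vector $a$ such that
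\begin{equation}\label{e:perp}
\int_{\R^2}u_\alpha^3\phi_\alpha=0\qquad\text{for all }\alpha .
\end{equation}
If $\sigma^je=0$ for a vector $e$, then $\rho^jB^*e=0$. Therefore $|B\rho^ja|^2=\sum_{j(\alpha)=j}u_\alpha^2|\phi_\alpha|^2$, and \eqref{e:kkt} becomes
\begin{equation}\label{e:lower}
1\leq\sum_\alpha\int_{\R^2}u_\alpha^2|\phi_\alpha|^2 .
\end{equation}
We shall prove that
\begin{equation}\label{e:upper}
\sum_\alpha\int_\HH|\N\phi_\alpha|^2\leq1 .
\end{equation}
Granting this, \eqref{e:ground} shows that each $\phi_\alpha$ is a constant multiple of $u_\alpha$. Then $\phi_\alpha=0$ by \eqref{e:perp}. This contradicts \eqref{e:lower} and finishes the proof.

To prove \eqref{e:upper}, consider the sections $s_{\alpha,n}=v_n^{j(\alpha)}\beta_\alpha$, and put $y_\alpha=\N\log u_\alpha$. Then
\[
|\N s_{\alpha,n}-y_\alpha s_{\alpha,n}|^2=|\N s_{\alpha,n}|^2-y_\alpha\cdot\N|s_{\alpha,n}|^2+|y_\alpha|^2|s_{\alpha,n}|^2 .
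\]
Let $U\Subset\HH$. We have $|s_{\alpha,n}|^2\to u_\alpha^2$ weakly in $W^{1,1}(U)$. The vectors $e_\alpha$ belonging to one bubble are orthonormal, and different bubbles occupy disjoint sets. So $\sum_\alpha\int_U|\N s_{\alpha,n}|^2\leq\int_\HH|\N(v_nB^*)|^2=\tr G$ for large $n$. It follows that
\[
\limsup_{n\to\infty}\sum_\alpha\int_U|\N s_{\alpha,n}-y_\alpha s_{\alpha,n}|^2\leq\tr G-\sum_\alpha\int_U|\N u_\alpha|^2 .
\]
The left side increases with $U$. By \eqref{e:total}, the right side tends to zero as $U$ exhausts $\HH$. So the left side vanishes.

Consequently the sections $\varepsilon_{\alpha,n}=s_{\alpha,n}/u_\alpha$ satisfy $\N\varepsilon_{\alpha,n}\to0$ in $L^2(U)$. For $j(\alpha)=j(\alpha')=j$ we also have
\[
\ip{\varepsilon_{\alpha,n},\varepsilon_{\alpha',n}}\to\delta_{\alpha\alpha'},\qquad\ip{\varepsilon_{\alpha,n},v_n^ja}\to\phi_\alpha\qquad\text{in }L^1(U).
\]
Given $\xi_\alpha\in C^\infty_c(U,\C^3)$, integration by parts therefore gives
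\[
\sum_j\int_U\Big\langle\sum_{j(\alpha)=j}\xi_\alpha\otimes\varepsilon_{\alpha,n},\,\N(v_n^ja)\Big\rangle\longrightarrow-\sum_\alpha\int_U\phi_\alpha\Div\overline{\xi_\alpha}.
\]
The sum on the left has finitely many nonzero terms. For these indices, disjointness gives $\sum_j\int_U|\N(v_n^ja)|^2\leq|a|^2=1$ when $n$ is large. By the Cauchy--Schwarz inequality, the limit has modulus at most $(\sum_\alpha\|\xi_\alpha\|_{L^2}^2)^{1/2}$. Since $U$ and the $\xi_\alpha$ are arbitrary, this is \eqref{e:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Let $\delta>0$ and $V'=(1+\delta)V_+$. The form $Q(u)-\int_{\dX}\ip{u,V'u}$ is negative definite on the given subspace. By density it is negative definite on the span of $N$ smooth, linearly independent sections $v$. For $G\in\cP_N$ we then have
\[
\tr(GE_v)\leq\int_{\dX}\tr(V'vGv^*)\leq\tfrac12\int_{\dX}\tr V'^2+\tfrac12q_v(G).
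\]
Proposition \ref{p:minmax} gives $\pi N\leq2\cJ(v)\leq(1+\delta)^2\int_{\dX}\tr V_+^2$. Now let $\delta\to0$.
\end{proof}

\section{Bound states of relativistic operators}

\subsection{The proof of the estimate in Theorem \ref{t:main}}

Write $T=T_A$. On the space
\[
\mathfrak F=H^1\big((0,\infty),L^2(\R^2,\C^r)\big)\cap L^2\big((0,\infty),\operatorname{dom}T\big)
\]
consider the energy
\[
\mathfrak e(F)=\int_0^\infty\big(\|\partial_tF\|^2+\|TF\|^2\big)\,dt=\int_\HH\big(|\partial_tF|^2+|(\N_x+iA)F|^2\big).
\]
Smooth functions with compact support in $\overline\HH$ are dense in $\mathfrak F$, because $C_c^\infty$ is a core for $T$. Kato's inequality and \eqref{e:trace} give $\sqrt\pi\,\|F(\cdot,0)\|_{L^4}^2\leq\mathfrak e(F)$.

For $f\in\operatorname{dom}T^{1/2}$ and $\delta>0$, the function $F=e^{-t(T+\delta)}f$ lies in $\mathfrak F$. By the spectral theorem, $\mathfrak e(F)\leq\ip{f,(T+\delta)f}$. In particular $\sqrt\pi\,\|f\|_{L^4}^2\leq\ip{f,Tf}$, so $T-V$ is well defined as a form sum.

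Suppose that $T-V$ has at least $N$ negative eigenvalues. For small $\delta$, the form
\[
\mathfrak e(F)-\int_{\R^2}\ip{F,VF}
\]
is negative definite on the extensions of the eigenfunctions. Hence it is negative definite on an $N$-dimensional space of smooth functions with compact support. It remains so when we replace $A$ by a smooth, compactly supported vector potential on $\overline\HH$ which is close to $A$ in $L^2$ on the supports. The resulting connection extends smoothly to $X$. Under the identification of $\HH$ with $X$, the potential becomes $\varphi^{-2}V$, and $\int\tr V_+^2$ is unchanged. Theorem \ref{t:general} now gives the estimate. \qed

\subsection{Sharpness for every number of states}\label{ss:sharp}

The function $(|x|^2+(1+t)^2)^{-1/2}$ is harmonic on $\HH$. So $u_0=(1+|x|^2)^{-1/2}$ satisfies $\sqrt{-\Delta}\,u_0=V_0u_0$, where
\[
V_0=(1+|x|^2)^{-1},\qquad\int_{\R^2}V_0^2=\pi .
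\]
Given $\delta>0$, approximation of $u_0$ in $\dot H^{1/2}$ gives an $f\in C_c^\infty$ with $\ip{f,\sqrt{-\Delta}\,f}<(1+\delta)\int V_0|f|^2$. Put
\begin{equation}\label{e:example}
V=(1+\delta)\sum_{j=1}^NV_0(\cdot-x_j).
\end{equation}
As the points $x_j$ move apart, $\int V^2\to(1+\delta)^2\pi N$, and the cross terms of $\sqrt{-\Delta}$ between the translates $f(\cdot-x_j)$ tend to zero. So $\sqrt{-\Delta}-V$ is eventually negative definite on the span of these translates. This completes the proof of Theorem \ref{t:main}. \qed

\subsection{The proof of Corollary \ref{c:sphere}}

There is a conformal map from $X$ to the Euclidean unit ball which is an isometry on the boundary. It turns $Q$ into $\int_{B^3}|\N u|^2+\frac12\int_{\Sph^2}|u|^2$. On the harmonic extension of a spherical harmonic of degree $\ell$, this form equals $(\ell+\frac12)\int_{\Sph^2}|u|^2$. So on harmonic extensions it is the form of $\sqrt{-\Delta_{\Sph^2}+1/4}$, and Theorem \ref{t:general} applies. For $V=\frac12$ both sides of the estimate equal one. \qed

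\section{The index of a surface potential}

\begin{proof}[Proof of Theorem \ref{t:surface}]
Fix an $N$-dimensional space on which the form is negative definite. As before, we may assume that $A$ is smooth with compact support. Map $\R^3$ conformally into $\Sph^3$ so that $\Sigma$ goes to the equator. The form becomes
\[
\int_{\Sph^3}\big(|\N u|^2+\tfrac34|u|^2\big)-\int_{\dX}\ip{u,Vu}
\]
on a bundle $\cE$ with smooth metric connection. Here $V$ has been rescaled, and $\int\tr V_+^2$ is unchanged.

Let $\iota$ be the reflection in the equator. Send $u$ to the section $(u,u\circ\iota)$ of $\cE\oplus\iota^*\cE$ over $X$. This turns our form into the form of Theorem \ref{t:general}, with the boundary potential
\[
\widetilde V=\frac14\begin{pmatrix}V&V\\V&V\end{pmatrix}.
\]
The nonzero eigenvalues of $\widetilde V$ are those of $V/2$. Hence $N\leq\frac1{4\pi}\int\tr V_+^2$.

For optimality, take $A=0$, $r=1$, and $V=1+\delta$ on the equator. Let $u$ be the even extension of the minimizer of $Q$ with boundary value one. Its energy is $4\pi$, by the computation in the proof of Corollary \ref{c:sphere}, so the form is negative at $u$. Since a point has zero capacity, the index on $\R^3$ is at least one. On the other hand, $\frac1{4\pi}\int V^2=(1+\delta)^2$.
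\end{proof}

\section{The proof of Theorem \ref{t:steklov}}

\begin{proof}[Proof of Theorem \ref{t:steklov}]
Identify the ball conformally with $X$, and write $g=\psi^4g_X$, where $g_X$ is the round metric. Conformal covariance gives
\begin{gather*}
\int_X\big(|\N u|_g^2+\tfrac18R_gu^2\big)\,dV_g+\tfrac14\int_{\dX}H_gu^2\,dA_g=Q(\psi u),\\
\int_{\dX}u^2\,dA_g=\int_{\dX}\psi^2(\psi u)^2 .
\end{gather*}
In particular $\sigma_1(g)>0$. The first $k$ eigenfunctions, multiplied by $\psi$, span a space to which Theorem \ref{t:general} applies with $V=\sigma_k(g)\psi^2$. Therefore
\[
\pi k\leq\sigma_k(g)^2\int_{\dX}\psi^4=\sigma_k(g)^2\Area(\partial B^3,g).
\]

For the reverse inequality, take the potential \eqref{e:example} with $N=k$ and transfer it to $\dX$. Each summand becomes a constant multiple of the conformal factor of a M\"obius transformation. So we obtain a smooth positive function $V$ on $\dX$, with $\int V^2$ as close to $\pi k$ as we like. By \S\ref{ss:sharp} and harmonic extension, $Q(u)-\int_{\dX}Vu^2$ is negative definite on a $k$-dimensional space. Choose a smooth positive $\psi$ on $X$ with $\psi^2=V$ on the boundary. The metric $g=\psi^4g_X$ then has $\sigma_k(g)\leq1$ and boundary area $\int V^2$.
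\end{proof}

\end{document}
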